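\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{result}[1]{\par\medskip\noindent\textbf{#1.}\itshape\ }{\par\medskip}

\newcommand{\Rsp}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\sca}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\cone}{cone}

\title{Curved $k$-Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  The cost of representing a $k$-distance exactly is governed by the
  complexity of one level in an arrangement of surfaces. For the Euclidean
  distance these surfaces can be taken to be hyperplanes, but for most other
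  distances they are curved. To our knowledge, no bound below the trivial
  $O(N^m)$ was available for a level of $N$ general algebraic surfaces in
  $\Rsp^m$, for any $m \geq 3$. In this paper, we prove the bound
  $O(N^{m-1/(m+1)+\eps})$ in every dimension, with an exponent that does not
  depend on the degree of the surfaces. For algebraic curves in the plane, we
  lower the known exponent from $5/3$ to $3/2+\eps$. The same bounds hold for
  the number of order-$k$ Voronoi regions of any continuous semi-algebraic
  distance.
\end{abstract}

\maketitle

\section{Introduction}

The distance to a measure \cite{ccm} lets geometric inference cope with
outliers. For a cloud of $N$ points it becomes the \emph{$k$-distance}, whose
square at $x$ is the mean of the $k$ smallest squared distances from $x$ to the
cloud. Guibas, M\'erigot, and Morozov \cite{witnessed} observed that an exact
description of this function needs one term for each order-$k$ Voronoi region,
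and proposed an approximation with $N$ terms. Other approximations and their
limits are studied in \cite{bcos,kpdtm,merigot}. The size of the exact
description is an instance of the $k$-set problem, one of the old open
questions of computational geometry.

The $k$-distance makes sense for any way of comparing a query to a data point
\cite{bcos}. One may use an $\ell_q$ norm, weight the points, give each of them
its own covariance matrix, replace them by segments, or let them move. In each
case the data define cost functions $F_1,\hdots,F_N : \Rsp^d \to \Rsp$, and the
function of interest is
\begin{equation}
\label{eq:kdist}
  F^{(k)}(x) = \min_{\abs{S} = k}\ \frac1k \sum_{i \in S} F_i(x).
\end{equation}
The subsets $S$ that matter can be read from the arrangement of the graphs of
the $F_i$ in $\Rsp^m$, where $m = d+1$ throughout the paper. The \emph{level}
of a point is the number of graphs strictly below it. The arrangement has
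$O(N^m)$ vertices, and the question is how many of them can have the same
level. The same question goes by the name of the \emph{$k$-level problem}.

\paragraph{Flat and curved levels}
For hyperplanes, which cover the Euclidean $k$-distance, a power of $N$ can be
saved in every dimension \cite{bfl,abfk}. In the plane, Dey's bound
$O(N^{4/3})$ \cite{dey} was recently improved by a small power \cite{openai}.
The known bounds are $O(N^{5/2})$ for $m=3$ \cite{sst} and $O(N^{4-1/18})$ for
$m=4$ \cite{sharir4}. In higher dimensions, the saving in the exponent obtained
by Rubin \cite{rubin} is of order $m^{-5}$. The lower bound of T\'oth
\cite{toth} is $N^{m-1}e^{\Omega(\sqrt{\log N})}$.

Much less is known for curved graphs. In the plane, a line of work that starts
with Tamaki and Tokuyama \cite{tt} gives $O(N^{3/2}\log N)$ for curves that
cross pairwise at most twice \cite{chan2,mt}. For algebraic curves of constant
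degree, Sharir and Zahl \cite{sz} proved $O(N^{5/3}\,\mathrm{polylog}\,N)$. In
$\Rsp^3$, subcubic bounds are known for triangles \cite{aacs}, and Chan
\cite{chan3} proved $O(N^{2.997})$ for pseudo-planes and pseudo-spherical
patches, where three surfaces share at most two points. For general algebraic
surfaces we know only of the bound $O(kN^{m-1+\eps})$ on the first $k$ levels
together \cite{sharir-env,cs}, which is trivial when $k$ is proportional to
$N$. Linearization does not help, because it raises the dimension.

\paragraph{Contributions}
We obtain a power saving for curved levels in all dimensions, under the
following hypothesis.
\begin{itemize}
\item[(H)] The functions $F_1,\hdots,F_N:\Rsp^d\to\Rsp$ are continuous, and
  their graphs are semi-algebraic sets of complexity at most a constant $s$.
\end{itemize}
It holds for polynomials of bounded degree. It also holds in the examples
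above, if $q$ is rational and the motions are algebraic of bounded degree. The
constants in the next two statements depend only on $m$, $s$ and $\eps$.

\begin{result}{Level Theorem (Theorems \ref{th:planar} and \ref{th:level})}
  Under (H), for every $k$ and every $\eps>0$, the number of vertices of level
  $k$ is
  $$O\big(N^{m-\frac{1}{m+1}+\eps}\big).$$
  For $m=2$, it is $O(N^{3/2+\eps})$.
\end{result}

\begin{result}{Representation Theorem (Theorem \ref{th:representation})}
  Under (H), the minimum in \eqref{eq:kdist} can be restricted to a family of
  $O(N^{d+1-\frac{1}{d+2}+\eps})$ subsets without changing the function. For
  $d=1$, a family of $O(N^{3/2+\eps})$ subsets suffices.
\end{result}

For instance, a level of algebraic surfaces in $\Rsp^3$ has $O(N^{11/4+\eps})$
vertices. For $m\geq4$ the Level Theorem also improves the bounds quoted above
for hyperplanes.

The proof starts from Lov\'asz's lemma \cite{lovasz,bfl}, by which a line meets
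few halving simplices. We extend it to curved surfaces and to semi-algebraic
vector fields, which we call \emph{tests}: a test points into the normal cone
of few vertices of a level. The main difficulty is to find tests that catch
most vertices. For hyperplanes this is done by a point selection theorem
\cite{abfk}, which does not apply here because the normal to a surface changes
from one vertex to the next. We build the tests instead from polynomial
partitions of spaces of tangent directions, and we recurse on the vertices that
they miss. The lifting of curves by their slopes comes from \cite{sz}, and the
use of the number of sheets of a partition below a point comes from Aronov and
Sharir \cite{as}. Rubin \cite{rubin} combines geometric partitions with a
recursion on the unpierced simplices in the flat case.

\paragraph{Outline}
Section \ref{sec:background} collects the tools and puts the graphs in generic
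position. Section \ref{sec:pierced} extends Lov\'asz's lemma and proves the
planar bound. The lemmas that produce tests appear in Section \ref{sec:tests}.
Section \ref{sec:counting} assembles them into the main result.

\section{Background}
\label{sec:background}

\subsection{Semi-algebraic sets}
A set has \emph{complexity} at most $s$ if it is a Boolean combination of sign
conditions on at most $s$ polynomials of degree at most $s$. The complexity of
a map is that of its graph. We say \emph{bounded} for bounded in terms of $m$,
$s$, and the degrees of the partitions in use, which are always constants. We
use the following standard facts \cite{bcr,bpr}.
\begin{itemize}
\item A set defined from sets of bounded complexity by a first-order formula of
  bounded length has bounded complexity. It has a bounded number of connected
  components, each of bounded complexity.
\item Semi-algebraic maps do not increase dimension, and
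  $\dim(\overline A\setminus A)<\dim A$ for non-empty $A$. A semi-algebraic
  function on $\Rsp^d$ is $C^1$ outside a closed set of dimension less than $d$.
\item If a subset of $\Rsp^q$ of dimension less than $q$ is defined by a formula
  with coefficients in a field $K$, then it lies in the zero set of a non-zero
  polynomial with coefficients in $K$.
\end{itemize}

\subsection{Partitions and coverings}
The \emph{cells} of a non-zero polynomial $f$ on $\Rsp^q$ are the connected
components of $\{f\neq0\}$. If $f$ has degree at most $D$, it has $O(D^q)$
cells \cite{warren}. The next theorem is due to Guth \cite{guth}; see
\cite{aaez} for its formulation with semi-algebraic sets.

\begin{theorem}[Partition]
  Consider at most $n$ semi-algebraic sets in $\Rsp^q$, of dimension at most $r$
  and complexity at most $s$. For every $D\geq1$, there is a non-zero polynomial
  of degree at most $D$ each of whose cells meets at most $Cn/D^{q-r}$ of the
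  sets. The constant $C$ depends only on $q$ and $s$.
\end{theorem}

We also need the lemma of Knaster, Kuratowski, and Mazurkiewicz \cite{kkm}. Its
version for open sets follows from the one for closed sets by shrinking the
cover.

\begin{lemma}[KKM]
  Let a simplex with $m$ facets be covered by sets $C_1,\hdots,C_m$, all closed
  or all relatively open. If $C_j$ is disjoint from the $j$-th facet for every
  $j$, then the sets have a common point.
\end{lemma}

\subsection{Vertices and generic position}
We write points of $\Rsp^m$ as $w=(x,y)$, with $x\in\Rsp^d$, and denote the
graph of $F_i$ by $H_i$. If $F_i$ is $C^1$ near $x$, we say that $H_i$ is
\emph{smooth} at $w$ and set $v_i(w)=(-\nabla F_i(x),1)$.

\begin{definition}
  A \emph{vertex} is a point $w$ that lies on exactly $m$ graphs, such that
  these graphs are smooth at $w$ and their normals $v_i(w)$ are linearly
  independent. Its \emph{normal cone} is the cone spanned by these normals.
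\end{definition}

Vertices are isolated points of the intersection of their graphs, so any $m$
graphs share $O(1)$ of them. To record tangent directions, let $\iota$ be the
inverse stereographic projection from $\Rsp^d$ onto the unit sphere
$\Sph^d\subseteq\Rsp^m$ minus the pole $(0,\hdots,0,1)$. Define
$$V_i=\{(w,\xi)\in\Rsp^m\times\Rsp^d;~ w\in H_i,\ H_i\text{ is smooth at }w,\
\sca{\iota(\xi)}{v_i(w)}=0\}.$$
This set has codimension $2$ in $\Rsp^{2m-1}$.

Let $F_i^0$ be the given functions, and let $K$ be the field generated by the
coefficients in their descriptions. We call the functions
$$F_i(x)=F_i^0(x)+\sca{\alpha_i}{x}+\beta_i$$
\emph{generic} if the $Nm$ coordinates of the parameters $(\alpha_i,\beta_i)$
are algebraically independent over $K$. Such parameters can be chosen
arbitrarily small. By the implicit function theorem and continuity, every
vertex survives a small perturbation and keeps its level. \emph{We therefore
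assume that the functions are generic}, until the proof of Theorem
\ref{th:representation}.

\begin{lemma}[Genericity]
\label{lemma:generic}
Generic functions have the following properties.
\begin{itemize}
\item[(i)] No point lies on more than $m$ graphs, and every point that lies on
  $m$ graphs is a vertex.
\item[(ii)] Let $Y\subseteq\Rsp^m\times(\Rsp^d)^m$ have bounded complexity and
  dimension less than $m^2$. There are $O(1)$ graphs that together contain every
  vertex $w\in H_{i_1}\cap\hdots\cap H_{i_m}$ with
  $(w,\nabla F_{i_1}(x),\hdots,\nabla F_{i_m}(x))\in Y$.
\item[(iii)] Let $\tau\subseteq\Rsp^m\times\Rsp^d$ have bounded complexity. All
  but $O(1)$ of the sets $V_i$ that meet $\overline\tau$ also meet $\tau$.
\end{itemize}
\end{lemma}

The sets $Y$ and $\tau$ are allowed to depend on the perturbed functions.

\begin{proof}
(i) A point $w\in H_i$ and the vector $\alpha_i$ determine $\beta_i$. The
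parameters for which $m+1$ given graphs meet thus form a set of dimension at
most $m+(m+1)d<m(m+1)$. For $m$ graphs, the pairs $(w,\alpha)$ form a space of
dimension $m^2$, in which non-smoothness and dependence of the normals are
conditions of positive codimension. In both cases the bad parameters satisfy a
non-trivial polynomial equation over $K$, so they are not generic.

For the other two claims, let $K'$ be obtained from $K$ by adjoining the
$p=O(1)$ coefficients that describe $Y$ or $\tau$. This lowers the transcendence
degree of the parameters by at most $p$. Hence, among pairwise disjoint blocks
of parameters, at most $p$ are algebraically dependent over $K'$.

(ii) The point $w$ and the $m$ gradients determine the parameters of the $m$
graphs, through a semi-algebraic map defined over $K$. The image of $Y$ under
this map has dimension less than $m^2$. So the parameters of every vertex in
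question form a block that is dependent over $K'$. Choose a maximal family of
such vertices with pairwise disjoint sets of graphs. It has at most $p$
members, and their graphs have the required property.

(iii) Let $A_i$ be the set of values of $(\alpha_i,\beta_i)$ for which $V_i$
meets $\tau$. Suppose that $(w,\xi)\in V_i\cap\overline\tau$. A tangent vector
to a graph is not vertical, so the first $d$ coordinates of $\iota(\xi)$ do not
all vanish. Given $(w',\xi')\in\tau$ close to $(w,\xi)$, a small change of
$\alpha_i$ therefore makes $v_i(w')$ orthogonal to $\iota(\xi')$. A small change
of $\beta_i$ then puts $w'$ on $H_i$. This shows that
$(\alpha_i,\beta_i)\in\overline{A_i}$. If $V_i$ misses $\tau$, then its
parameters lie in $\overline{A_i}\setminus A_i$ and are dependent over $K'$.
This happens for at most $p$ indices.
\end{proof}

\section{Pierced Vertices}
\label{sec:pierced}

From now on $k$ is fixed. A \emph{test} is a map $z:\Rsp^m\to\Rsp^m$ of bounded
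complexity, not necessarily continuous. It \emph{pierces} a vertex $w$ if $z(w)$
lies in the interior of the normal cone of $w$. A \emph{region of depth $h$} is
an intersection of $h$ subsets of $\Rsp^m$ of bounded complexity.

\subsection{Lov\'asz's lemma for tests}
Let $R$ be an ordered set of $m-1$ indices, and let $v_R$ be the list of the
corresponding normals. Denote by $\gamma_R$ the part of $\bigcap_{i\in R}H_i$
where these graphs are smooth and their normals are independent. It is a $C^1$
curve with $O(1)$ components. We orient it by the tangent vector $T$ defined by
$\sca{T}{v}=\det(v_R,v)$.

By the Genericity Lemma, the level changes along $\gamma_R$ only at vertices.
At a vertex $w\in\gamma_R\cap H_p$, the derivative of $y-F_p(x)$ along $T$ is
$\det(v_R,v_p)$. So the level changes by
$$\sigma(w,R):=\sign\det(v_R(w),v_p(w)).$$
The vertices of level $k$ are exactly the transitions between the values $k$
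and $k+1$. Consequently, \emph{along any arc of $\gamma_R$, the signs
$\sigma(w,R)$ of the vertices of level $k$ alternate.}

\begin{lemma}[Piercing]
\label{lemma:piercing}
Let $\Omega$ be a region of depth $h$ that meets at most $M$ graphs. A test
pierces $O((h+1)M^{m-1})$ vertices of level $k$ in $\Omega$.
\end{lemma}

\begin{proof}
Add to the test $z$ a small generic constant vector, so that pierced vertices
stay pierced. Choose also a generic vector $e$ whose last coordinate is
negative. There are finitely many vertices. At each vertex $w$, we may thus
assume that the ray $\{z(w)+te;~t\geq0\}$ starts off the boundary of the normal
cone, and meets this boundary only transversally, in the interior of facets.
For $w\in\gamma_R$, let
$$\varphi_R(w)=\begin{cases}
-\sign\det(v_R(w),e) & \text{if the ray meets } \cone(v_R(w)),\\
0 & \text{otherwise.}\end{cases}$$
At a vertex $w$, the product $\sigma(w,R)\varphi_R(w)$ is $+1$ if the ray leaves
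the normal cone through the facet $\cone(v_R)$, and $-1$ if it enters through
it. All normals have last coordinate $1$, so the ray ends outside the cone.
Summing over the $m$ facets gives $1$ if $w$ is pierced, and $0$ otherwise. The
number of pierced vertices is therefore
$$\sum_R\ \sum_{w}\sigma(w,R)\,\varphi_R(w),$$
where $w$ ranges over the vertices of level $k$ in $\gamma_R\cap\Omega$.

The function $\varphi_R$ has bounded complexity. Hence $\gamma_R\cap\Omega$
splits into $O(h+1)$ arcs and points on which it is constant. By alternation,
each of them contributes at most $1$ to the sum. At most $M^{m-1}$ curves
$\gamma_R$ meet $\Omega$, and the claim follows.
\end{proof}

\subsection{The planar bound}
In the plane, the vertices that escape a family of tests split into groups that
inherit most of the alternation. This gives a better exponent than the general
argument, and it serves as an introduction to it.

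\begin{theorem}[Planar Bound]
\label{th:planar}
For $m=2$, there are $O(N^{3/2+\eps})$ vertices of level $k$.
\end{theorem}

\begin{proof}
At a vertex $w\in H_i\cap H_p$, set $\sigma(w,i)=\sign(F_i'(x)-F_p'(x))$. Let
$E$ be a set of vertices of level $k$. List the vertices of $E$ on each graph
$H_i$ from left to right, and cut the lists into \emph{runs} in which the signs
$\sigma(w,i)$ alternate. Denote by $b(E)$ the least possible total number of
runs. If $E$ is the whole level, then $b(E)\leq N$.

Suppose that $E$ involves at most $n$ graphs. Lift each of them to the curve
$J_i=\{(x,F_i(x),F_i'(x))\}$ in $\Rsp^3$. The Partition Theorem gives a
polynomial $f$ of degree at most $D$, with at most $CD^3$ cells, each meeting at
most $Cn/D^2$ of these curves. Here $C\geq2$ does not depend on $D$. A vertex
lifts to a vertical segment that joins its two curves. Let $E_0$ consist of the
vertices of $E$ whose segment meets $\{f=0\}$. For a cell $\tau$, let $E_\tau$
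consist of those whose segment lies in $\tau$. We claim that
\begin{equation}
\label{eq:planar}
\abs{E_0}\leq D\,b(E)+O_D(n),\qquad
\sum_\tau b(E_\tau)\leq b(E)+2\abs{E_0}+O_D(n).
\end{equation}

Let $\lambda(w,a)$ be the number of real roots of $f(w,\cdot)$ smaller than $a$,
or $0$ if this polynomial vanishes identically. Consider the sum
$$\sum_i\ \sum_{w\in E\cap H_i}\sigma(w,i)\,\lambda(w,F_i'(x)).$$
Each vertex contributes a non-negative amount. A vertex of $E_0$ contributes at
least $1$, unless $f$ vanishes at an endpoint of its segment. By part (ii) of
the Genericity Lemma, there are $O_D(n)$ such exceptions. On the other hand,
$\lambda$ takes values in $[0,D]$ and changes $O_D(1)$ times along each $J_i$.
Cutting the runs at these changes leaves $b(E)+O_D(n)$ pieces, each contributing
at most $D$. This proves the first inequality.

For the second, remove the vertices of $E_0$ from the runs, and also cut the
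runs where $J_i$ changes cell. Each remaining piece is a run of a single set
$E_\tau$.

We now iterate on the sets $E_\tau$. Generation $j$ has at most $(CD^3)^j$ sets,
each involving at most $N(C/D^2)^j$ graphs. The product of these two numbers is
$N_j=N(C^2D)^j$. By \eqref{eq:planar}, the total number $B_j$ of runs in
generation $j$ satisfies $B_{j+1}\leq(2D+1)B_j+O_D(N_j)$. It follows that
$B_j=O_D((j+1)N_j)$, and the same bound holds for the number of vertices set
aside in generation $j$. No vertex remains once $j\geq\log N/\log(D^2/C)$. For a
large enough constant $D$, the total is $O(N^{3/2+\eps})$.
\end{proof}

\section{Finding Tests}
\label{sec:tests}

In higher dimensions, we find a point inside a normal cone in three steps.
First we find vectors that realize all the sign patterns on the normals. Among
them we then select a coordinate system in which the cone is wide after the
axes are rescaled. Finally we choose the scaling from a bounded list. The first
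and the last steps can fail, and Section \ref{sec:counting} shows that they
rarely do.

\subsection{Sign patterns}
The first lemma is a parametrized form of a covering theorem of Lebesgue type:
in a cover of a $d$-simplex with multiplicity at most $d$, some set meets all
the facets (see e.g.\ \cite{karasev}).

\begin{lemma}[Orthant]
\label{lemma:orthant}
Let $f$ be a non-zero polynomial of bounded degree on $\Rsp^m\times\Rsp^d$.
There are finite sets $U(w)\subseteq\Sph^d$, for $w\in\Rsp^m$, such that
$\{(w,u);~u\in U(w)\}$ has bounded complexity, and every vertex
$w\in H_{i_1}\cap\hdots\cap H_{i_m}$ has one of the following properties.
\begin{itemize}
\item[(a)] Some cell $\tau$ of $f$ is such that, for every $j$, the set
  $\overline\tau\cap V_{i_j}$ contains a point of the form $(w,\xi_j)$.
\item[(b)] For every $\theta\in\{\pm1\}^m$, some $u\in U(w)$ satisfies
  $\theta_j\sca{u}{v_{i_j}(w)}\geq0$ for all $j$.
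\end{itemize}
\end{lemma}

\begin{proof}
Fix $w$. The closed sets $A_\tau=\{\xi;~(w,\xi)\in\overline\tau\}$ cover
$\Rsp^d$. Set $Y_d=\Rsp^d$, and let $Y_{j-1}$ be the union, over all $\tau$, of
the boundaries of $A_\tau\cap Y_j$ relative to $Y_j$. The sets $Y_j$ are closed
and $\dim Y_j\leq j$. Let $U(w)$ consist of the pole and the finite set
$\iota(Y_0)$. This is a first-order definition of bounded length.

Suppose that $w$ is a vertex at which (b) fails for $\theta$. The inequalities
in (b) define a spherical simplex that avoids $U(w)$, and in particular the
pole. Its preimage under $\iota$ is a topological simplex $O\subseteq\Rsp^d$
that avoids $Y_0$. The $j$-th facet of $O$ consists of points $\xi$ with
$(w,\xi)\in V_{i_j}$. If (a) fails too, then each $A_\tau$ misses a facet of
$O$.

We construct open subsets $N_1,\hdots,N_d$ of $O$ such that
$N_1\cup\hdots\cup N_j$ contains $Y_j\cap O$. Given the first $j-1$ of them, the
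uncovered part of $Y_j\cap O$ is a compact subset of $Y_j\setminus Y_{j-1}$.
There, the trace of each $A_\tau$ is both open and closed. So this compact set
splits into finitely many disjoint compact pieces, each contained in some
$A_\tau$. Enlarge the pieces to disjoint open sets, each of which still misses a
facet, and let $N_j$ be their union.

The enlarged pieces from all $d$ steps cover $O$, and no point lies in more than
$d$ of them. Assign each piece to a facet that it misses, and let $C_j$ be the
union of the pieces assigned to the $j$-th facet. The KKM Lemma gives a point
that lies in $m=d+1$ different pieces, a contradiction.
\end{proof}

\subsection{Frames}
A \emph{frame} is an ordered basis $u_1,\hdots,u_m$ of $\Rsp^m$. Set
$\delta=(2m^3)^{-m}$.

\begin{definition}
  Vectors $v_1,\hdots,v_m$ are \emph{balanced} in a frame if the matrix
  $G_{jl}=\sca{u_l}{v_j}$ has no zero entry, and
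  $$\abs{\det G}\ \geq\ \delta\prod_j\abs{G_{jj}}\ \geq\
  \delta\prod_j\abs{G_{j\pi(j)}}\quad\text{for every permutation }\pi.$$
\end{definition}

In other words, little cancellation occurs in the expansion of the determinant.

\begin{lemma}[Frame]
\label{lemma:frame}
Let $v_1,\hdots,v_m\in\Rsp^m$, and let $U\subseteq\Rsp^m$ be finite. Suppose
that no product $\sca{u}{v_j}$ with $u\in U$ vanishes, and that the signs of
$(\sca{u}{v_j})_j$ take all $2^m$ patterns. Then the $v_j$ are balanced in a
frame made of vectors of $U$.
\end{lemma}

\begin{proof}
Let $\Delta=\{t\in\Rsp^m;~t\geq0,\ \sum_jt_j=1\}$. For $t\in\Delta$ and
$u\in U$, let $u[t]$ be the vector $(t_j\sca{u}{v_j})_j$ divided by its
$\ell_\infty$ norm. It depends continuously on $t$. With $\eta=1/(2m^2)$, define
the closed sets
$$C_j=\Big\{t\in\Delta;~\max_{u\in U}\abs{\sca{c}{u[t]}}\geq\eta
\text{ whenever }\norm{c}_\infty=c_j=1\Big\}.$$
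Taking for $c$ the $j$-th coordinate vector shows that $C_j$ misses the facet
$t_j=0$.

We claim that these sets cover $\Delta$. Suppose that $t$ lies in none of them,
and let $c^1,\hdots,c^m$ be vectors that witness this. Let $c=\sum_j\zeta_jc^j$,
with independent coefficients $\zeta_j$ uniform in $[-1,1]$. Since $c^j_j=1$,
the event $\abs{c_j}<1/(2m)$ has probability at most $1/(2m)$. So we can choose
the coefficients in such a way that $\abs{c_j}\geq1/(2m)$ for all $j$. For every
$u\in U$ we have $\abs{\sca{c}{u[t]}}<m\eta=1/(2m)$. Now take the vector $u$
that has the sign pattern of $c$. All the terms of $\sca{c}{u[t]}$ are
non-negative and one of them is at least $1/(2m)$, a contradiction.

The KKM Lemma gives a point $t$ common to all the $C_j$. Its coordinates are
positive, and $\max_u\abs{\sca{c}{u[t]}}\geq\eta\norm{c}_\infty$ for every $c$.
In particular the vectors $u[t]$ span $\Rsp^m$. Choose $m$ of them that form the
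rows of a matrix $A$ with the largest possible $\abs{\det A}$. By Cramer's rule,
every $u[t]$ is a combination of these rows with coefficients in $[-1,1]$. Hence
$\norm{Ac}_\infty\geq(\eta/m)\norm{c}_\infty$ for all $c$. The eigenvalues of
$A^{-1}$ thus have modulus at most $m/\eta$, and
$\abs{\det A}\geq(\eta/m)^m=\delta$.

Every term in the expansion of $\det A$ is at most $1$ in absolute value. The
ratio between a determinant and its largest term is unchanged by transposition
and by rescaling rows and columns. It only remains to order the chosen vectors
so that the diagonal term is the largest.
\end{proof}

\subsection{Scaling the axes}
For vectors that are balanced in a frame, define the \emph{ratios}
$$r_{jl}=\abs{G_{jl}/G_{jj}},\qquad j\neq l.$$
A \emph{cycle} is a cyclic sequence of $\ell$ distinct indices, with
$2\leq\ell\leq m$. Since the diagonal term is the largest, the product of the
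ratios along any cycle is at most $1$. The next lemma says that upper bounds on
the ratios suffice to pierce the cone, provided that they retain this property.

\begin{lemma}[Scaling]
\label{lemma:scaling}
Let $v_1,\hdots,v_m$ be balanced in a frame. Let $\rho_{jl}\geq r_{jl}$ be real
numbers whose product along every cycle is at most $1$. Then the interior of
$\cone(v_1,\hdots,v_m)$ contains one of $O(1)$ vectors that are fixed
semi-algebraic functions of the frame and of the $\rho_{jl}$.
\end{lemma}

\begin{proof}
Let $t_j$ be the largest product of the numbers $\rho$ along a path of distinct
indices starting at $j$, where the trivial path has product $1$. Removing a
cycle from a walk does not decrease its product, so $t_j\geq\rho_{jl}t_l$.
Consider the linear isomorphism $Lz=(t_l\sca{u_l}{z})_l$, and the vectors
$$b_j=\frac{Lv_j}{t_j\abs{G_{jj}}}.$$
Their coordinates lie in $[-1,1]$, and $\abs{\det(b_1,\hdots,b_m)}\geq\delta$.
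The inverse of this matrix therefore has entries at most $m!/\delta$ in absolute
value. So the interior of $\cone(b_1,\hdots,b_m)$ contains a ball centered at
$\sum_jb_j\in[-m,m]^m$, whose radius depends only on $m$. A fixed finite subset
$\Lambda$ of this cube meets all such balls, and the vectors of $L^{-1}\Lambda$
are as required.
\end{proof}

\section{Counting the Vertices of a Level}
\label{sec:counting}

The recursion keeps track of a part of the space, and of a list of candidates
for each of the $m$ graphs of a vertex. Fix $\eps\in(0,1)$.

\begin{definition}
  A \emph{subproblem} of depth $h$ consists of a region $\Omega$ of depth $h$,
  sets of indices $X_1,\hdots,X_m$, and positive real numbers
  $M,n_1,\hdots,n_m$, such that $\Omega$ meets at most $M$ graphs and
  $\abs{X_j}\leq n_j$. Its \emph{vertices} are the vertices of level $k$ in
  $\Omega$ whose graphs can be labeled $i_1\in X_1,\hdots,i_m\in X_m$. Its
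  \emph{weight} is
  $$\Psi=M^{\frac{m-1}{m+1}}\,(n_1\cdots n_m)^{\frac{m}{m+1}+\eps}.$$
\end{definition}

\begin{lemma}[Subdivision]
\label{lemma:subdivision}
Every subproblem of depth $h$ with $M\geq1$ has a finite family of
\emph{children}, which are subproblems of depth $h+1$ with the following
properties. Their parameters $M'$ are at most $M/2$, their weights add up to at
most $\Psi/2$, and they contain all but $O((h+1)M^{m-1})$ of its vertices.
\end{lemma}

\begin{proof}
We use two constants $D_1\ll D_2$, which depend only on $m$, $s$ and $\eps$. Fix
a labeling of each vertex of the subproblem, and write $v_1,\hdots,v_m$ for its
normals in this order. A single graph contains $O(M^{m-1})$ vertices in
$\Omega$. We may therefore discard the vertices on any $O(1)$ graphs. By part
(ii) of the Genericity Lemma, we may also discard the vertices that satisfy a
condition of bounded complexity and positive codimension on $w$ and the
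gradients.

\smallskip\noindent\emph{First partition.}
Apply the Partition Theorem with degree $D_1$ to the graphs that meet $\Omega$,
to get a polynomial $g(w)$. For each $j$, apply it to the sets $V_i$ with
$i\in X_j$, to get a polynomial $f_j(w,\xi)$. Let $f=gf_1\cdots f_m$. Each cell
$\tau$ of $f$ projects into a cell $\omega$ of $g$, and defines a child with
$$\Omega'=\Omega\cap\omega,\qquad X_j'=\{i\in X_j;~V_i\text{ meets }\tau\}.$$
We can take $M'=CM/D_1$ and $n_j'=Cn_j/D_1^2$, where $C$ does not depend on
$D_1$. There are $O(D_1^{2m-1})$ such children, and
$$(2m-1)-\frac{m-1}{m+1}-2m\cdot\frac{m}{m+1}=0.$$
Their total weight is thus $O(D_1^{-2m\eps})\Psi$. We choose $D_1$ so that it is
at most $\Psi/4$, and so that $M'\leq M/2$.

Apply the Orthant Lemma to $f$. Discard the vertices with $g(w)=0$, and those on
the graphs that are exceptional in part (iii) of the Genericity Lemma for some
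cell $\tau$. A remaining vertex with property (a) belongs to the child defined
by $\tau$. Indeed, each of its sets $V_{i_j}$ meets $\tau$, and $w$ lies in
$\overline\omega\setminus\{g=0\}=\omega$.

Next, discard the vertices with $\sca{u}{v_j}=0$ for some $u\in U(w)$ and some
$j$. For each $w$, this confines a gradient to finitely many hyperplanes, so the
condition has positive codimension. By the Frame Lemma, every remaining vertex
with property (b) has its normals balanced in a frame taken from $U(w)$. The
sets $U(w)$ have bounded size. Listing them in lexicographic order, we obtain a
bounded number of \emph{frame fields} $w\mapsto(u_1(w),\hdots,u_m(w))$, each
defined on a subset of $\Rsp^m$. Their number and complexity are bounded in
terms of $m$, $s$ and $D_1$.

\smallskip\noindent\emph{Second partition.}
Fix a frame field, and consider the vertices whose normals are balanced in it.
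In this step the constants may depend on $D_1$. Those that enter the weights do
not depend on $D_2$. For $j\neq l$ and $i\in X_j$, let
$$W_i^{jl}=\left\{(w,r);~w\in H_i,\
r=\abs{\frac{\sca{u_l(w)}{v_i(w)}}{\sca{u_j(w)}{v_i(w)}}}\right\},$$
where $w$ is restricted to the points at which the ratio is defined. This set
has dimension at most $m-1$ in $\Rsp^{m+1}$. The Partition Theorem gives a
polynomial $f_{jl}(w,r)$ of degree at most $D_2$ whose cells meet
$O(n_j/D_2^2)$ of these sets. Multiplying $m+1$ partition polynomials, we also
get a polynomial $g'(w)$ of degree $O(D_2)$. Each of its cells meets $O(M/D_2)$
of the graphs that meet $\Omega$, and $O(n_j/D_2)$ of the graphs indexed by
$X_j$.

Discard the vertices with $g'(w)=0$, and those with $f_{jl}(w,r_{jl})=0$ for
some $j\neq l$. The latter condition has positive codimension, for the following
reason. Outside a proper algebraic set of points $w$, the polynomial
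$f_{jl}(w,\cdot)$ has finitely many roots. Since $u_j(w)$ and $u_l(w)$ are
independent, $r_{jl}$ is not constant on any open set of gradients.

For a remaining vertex, let $\rho_{jl}$ be the smallest root of
$f_{jl}(w,\cdot)$ larger than $r_{jl}$, or $+\infty$ if there is none. Suppose
first that the product of these numbers along every cycle is at most $1$. Then
they are all finite, and the Scaling Lemma applies. There is one test for each
choice of the ranks of the roots and of a vector in that lemma; we extend it by
$0$ where it is undefined. These $O(1)$ tests pierce all the vertices in
question. Their complexity does not depend on $h$. By the Piercing Lemma there
are $O((h+1)M^{m-1})$ such vertices, and we discard them.

Otherwise the product exceeds $1$ along some cycle. To simplify the notation,
suppose that this cycle is $(1,\hdots,\ell)$, and read $j+1$ modulo $\ell$. The
product of the ratios $r_{j,j+1}$ is at most $1$. By continuity, there are
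numbers $r'_j\in[r_{j,j+1},\rho_{j,j+1})$ with $r'_1\cdots r'_\ell=1$. The point
$(w,r_j')$ lies in the same cell of $f_{j,j+1}$ as
$(w,r_{j,j+1})\in W_{i_j}^{j,j+1}$. In particular $(w,r')$ belongs to
$$\Big\{(w,r')\in\Rsp^m\times(0,\infty)^\ell;~\prod_jr'_j=1,\
g'(w)\prod_jf_{j,j+1}(w,r_j')\neq0\Big\}.$$
Eliminating $r'_\ell$ and clearing denominators identifies the components of
this set with cells of a polynomial of degree $O(D_2)$ in $m+\ell-1$ variables.
So there are $O(D_2^{m+\ell-1})$ of them.

Each component determines a cell $\omega$ of $g'$ and, for $j\leq\ell$, a cell
$\tau_j$ of $f_{j,j+1}$. It defines a child with $\Omega'=\Omega\cap\omega$ and
$$X_j'=\begin{cases}
\{i\in X_j;~W_i^{j,j+1}\text{ meets }\tau_j\} & \text{if } j\leq\ell,\\
\{i\in X_j;~H_i\text{ meets }\omega\} & \text{if } j>\ell.
\end{cases}$$
Our vertex belongs to the child of the component that contains $(w,r')$. For
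these children, $M'=O(M/D_2)$ and
$n_1'\cdots n_m'=O(n_1\cdots n_m/D_2^{m+\ell})$. Since
$$(m+\ell-1)-\frac{m-1}{m+1}-(m+\ell)\frac{m}{m+1}=\frac{\ell-m}{m+1}\leq0,$$
their total weight is $O(D_2^{-m\eps})\Psi$. The number of frame fields and of
cycles does not depend on $D_2$. We can thus choose $D_2$ so that all the
children of the second partition have $M'\leq M/2$ and total weight at most
$\Psi/4$.
\end{proof}

\begin{theorem}[Level]
\label{th:level}
Under (H), the number of vertices of level $k$ is
$O(N^{m-\frac1{m+1}+\eps})$ for every $\eps>0$.
\end{theorem}

\begin{proof}
Let $Q=1+\log_2N$. We show that, for a suitable constant $A$, every subproblem
of depth $h$ with $M\leq N/2^h$ has at most $AQ\Psi$ vertices. We use downward
induction on $h$.

If $M<1$, or if some $n_j<1$, there is no vertex. This covers all depths
$h>\log_2N$. In the other cases, write $\Pi=n_1\cdots n_m\geq1$. The weight
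satisfies
$$\Psi\ \geq\ (M^{m-1})^{\frac1{m+1}}\,\Pi^{\frac m{m+1}}\ \geq\
\min(M^{m-1},\Pi).$$
If $\Pi\leq M^{m-1}$, the subproblem has $O(\Pi)=O(\Psi)$ vertices, because $m$
graphs share $O(1)$ of them. If $\Pi>M^{m-1}$, the Subdivision Lemma and the
induction hypothesis bound the number of vertices by $AQ\Psi/2+O(Q\Psi)$. In
both cases it is at most $AQ\Psi$ when $A$ is large enough.

The whole level is the subproblem with $\Omega=\Rsp^m$, with full lists, and
with $M=n_1=\hdots=n_m=N$. Its weight is $N^{m-\frac1{m+1}+m\eps}$. Renaming
$\eps$ concludes the proof.
\end{proof}

We now return to the $k$-distance. No general position is assumed in the next
statement.

\begin{theorem}[Representation]
\label{th:representation}
Under (H), there is a family $\mathcal S$ of $O(N^{d+1-\frac1{d+2}+\eps})$
subsets of size $k$ such that
$$F^{(k)}(x)=\min_{S\in\mathcal S}\ \frac1k\sum_{i\in S}F_i(x)
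\quad\text{for all }x\in\Rsp^d.$$
For $d=1$, there is such a family of size $O(N^{3/2+\eps})$.
\end{theorem}

\begin{proof}
Suppose first that the functions are generic. For a subset $S$ of size $k$, let
$P_S\subseteq\Rsp^m$ be the open set of points strictly above the graphs indexed
by $S$ and strictly below the others. Let $\mathcal S$ consist of the subsets
with $P_S\neq\emptyset$. At a rational point $x$, the values $F_i(x)$ are
distinct by genericity, so the indices of the $k$ smallest form a member of
$\mathcal S$. The identity holds at these points, and by continuity it holds
everywhere.

To count $\mathcal S$, choose a closed cube $B$ that meets every non-empty
$P_S$. Let $w_S$ be the lexicographically smallest point of
$\overline{P_S}\cap B$, and let $I$ index the graphs through it. Then
$\abs I\leq m$, and $S$ is determined by $w_S$ and $S\cap I$. If $\abs I=m$, the
point $w_S$ is a vertex whose level is between $k-m$ and $k$. Theorems
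\ref{th:planar} and \ref{th:level} bound the number of these vertices.

If $\abs I<m$, let $P'$ be defined like $P_S$, using only the graphs indexed by
$I$. The two sets agree near $w_S$, so $w_S$ is a local lexicographic minimum of
$\overline{P'}\cap B$. The set of these local minima has bounded complexity. It
contains no arc, because the lexicographic order is strictly monotone along
some subarc of any semi-algebraic arc. So it has $O(1)$ points, and this case
accounts for $O(N^{m-1})$ subsets.

For arbitrary functions, take a sequence of generic perturbations that tend to
zero. There are finitely many families of subsets, so the same $\mathcal S$
occurs infinitely often. The identity passes to the limit at every $x$.
\end{proof}

The members of $\mathcal S$ in the generic case are the labels of the non-empty
open order-$k$ Voronoi regions. Such a region stays non-empty under a small
perturbation. Hence the theorem also bounds the number of these regions for any
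functions that satisfy (H).

\section{Discussion}
\label{sec:discussion}

We end with an extension, two examples, and the limits of the method.

\paragraph{Surface patches}
Continuity is not essential in the Level Theorem. Consider partially defined
semi-algebraic functions of bounded complexity, extended by $+\infty$. Count the
vertices of level $k$ near which each function is either Lipschitz or
identically $+\infty$; in general position, this is all of them. Truncate the
values of the functions to an interval that contains the heights of these
vertices in its interior. Then replace each truncated function $F$ by
$$x\mapsto\inf_{x'}\big(F(x')+\kappa\norm{x-x'}\big).$$
The new functions satisfy (H), with a complexity independent of $\kappa$. For
large $\kappa$ they agree with the truncated ones near the vertices in question,
which keep their level. So the same bounds hold for patches, and hence for
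algebraic surfaces of bounded degree cut into monotone pieces.

\paragraph{Examples}
For $N$ sites of bounded complexity in the plane and a continuous
semi-algebraic distance, the order-$k$ Voronoi diagram has $O(N^{11/4+\eps})$
regions for every $k$. If $N$ points and a query move in any fixed dimension
along polynomial trajectories of bounded degree, the set of the $k$ nearest
neighbors of the query takes $O(N^{3/2+\eps})$ values, ignoring ties.

\paragraph{Remaining gap}
We do not claim that the exponents are optimal, and we know of no lower bound
that exceeds $N^{m-1}$ by a fixed power under (H). For lines and for planes in
$\Rsp^3$, the bounds of \cite{dey,openai,sst} remain better than ours. The
planar proof gains over the general one because its subproblems inherit the
alternation of signs, so that the cost of their tests is charged only to their
own curves. In higher dimensions, consecutive vertices on a curve $\gamma_R$ may
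fall into different children, and we pay for all the graphs that meet the
region. Removing this loss is a natural next step. Another is to obtain a bound
that improves on $O(kN^{m-1+\eps})$ for small values of $k$ as well.

\end{document}
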